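\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Complex Valued Analytic Torsion for Flat Bundles over Pseudomanifolds and over Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}
\footnotesize
\centerline{ABSTRACT}

The Cheeger--M\"uller theorem for the complex valued torsion of Cappell and Miller is extended from closed, oriented, odd dimensional manifolds to all compact triangulated pseudomanifolds. Boundaries, corners and singularities of any depth are allowed, the flat bundle is arbitrary, and the metric need only be measurable and quasi-isometric to a piecewise flat one. The analytic torsion equals the combinatorial intersection torsion times a positive local factor, which depends on the bundle only through its rank. For piecewise flat metrics this factor is computed as a product of explicit spectral invariants of the links of the simplices. The main tool is a Mayer--Vietoris formula for analytic torsion over an open cover.

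\vspace{.1in}

\S 1: Introduction.

\S 2: Coupling the $L^2$ de Rham complex to a flat bundle.

\S 3: Quotients of algebraic torsions.

\S 4: Definition of the analytic torsion.

\S 5: Combinatorial torsion for flat bundles over pseudomanifolds.

\S 6: A Mayer--Vietoris formula.

\S 7: Comparison of the torsions: The Cheeger--M\"uller theorem for pseudomanifolds.

\S 8: The constant for a piecewise flat metric.

\S 9: Heat operators and zeta functions on cones.
\end{flushleft}

\normalsize

\section{Introduction:}

Cheeger and M\"uller \cite{C1,M} proved that the analytic torsion of Ray and Singer \cite{RS} agrees with the Reidemeister--Franz torsion. Cappell and Miller \cite{CM} defined a complex valued version of the square of each invariant, for an arbitrary flat bundle $F$. They proved that the two agree on a closed, oriented, odd dimensional smooth manifold.

Here their theorem is extended to every compact triangulated pseudomanifold $X$. There is no condition on the dimension, the orientability, the boundary, or the depth of the singularities, and no Witt condition. The result, Theorem \ref{main}, is
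$$
\tau_{an}(X,F)=c(X)^{\rk F}\,\tau_{comb}(X,F),
$$
with $c(X)>0$ independent of $F$. Thus the two torsions have the same phase, with no ambiguity of sign. The metric may be merely measurable. In that case heat expansions need not exist, and the formula is stated with a cutoff in the time variable. The quotient of the analytic torsions of two bundles of equal rank is always defined by zeta functions, and always equals the combinatorial quotient.

For a smooth manifold with boundary, $c(X)$ is given by the classical theorems for the trivial line bundle. For general singular spaces no such theorem was available. Theorem \ref{flat} supplies one for every piecewise flat metric:
$$
c(X)=\prod_\sigma \mathfrak c(L_\sigma)^{(-1)^{\dim\sigma}} .
$$
The product runs over the simplices. The number $\mathfrak c(L_\sigma)$ is given explicitly by the spectrum, the harmonic forms and the integral intersection homology of the normal link $L_\sigma$.

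\vspace{.1in}
For closed manifolds, non-unitary bundles were treated by Bismut and Zhang \cite{BZ} using Hermitian metrics. Other complex valued torsions were studied by Burghelea and Haller, Su and Zhang, and Braverman and Kappeler \cite{BH,SZ,BK}. With a boundary, the real valued theorem is due to L\"uck and Vishik \cite{Luck,V} for product metrics, and to Br\"uning and Ma \cite{BM} in general. Huang \cite{H} constructed a Cappell--Miller torsion on manifolds with boundary, and proved a gluing formula for it when the Hermitian metric is flat. Su \cite{S} proved a Cheeger--M\"uller theorem for the Burghelea--Haller torsion, assuming a product structure at the boundary and a nondegenerate symmetric bilinear form on $F$. Corollary \ref{smooth} needs none of these assumptions.

The problem for pseudomanifolds goes back to Dar \cite{D}, who defined an intersection torsion. Lesch \cite{Le} proved a gluing formula along smooth hypersurfaces with product collars. For isolated conical singularities, comparison theorems were obtained by Ludwig \cite{Lud} and by Hartmann and Spreafico \cite{HS}. Wedge singularities of depth one were treated, under parity and further assumptions, by Albin, Rochon and Sher \cite{ARS} and by Hartmann and Vertman \cite{HV}. We know of no earlier comparison theorem for singularities of arbitrary depth, even for the trivial bundle.

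Two limitations should be noted. Our bundles are defined on all of $X$, so the bundles of \cite{ARS}, which are acyclic on the links, are not covered. Also, for metrics which are neither smooth nor piecewise flat, the constant is expressed in local terms but is not evaluated.

\vspace{.1in}
The main difficulty is that Morse theory and heat kernel parametrices are not available in this generality. We use the \v Cech--de Rham complex of an open cover instead, and multiply its \v Cech differential by a parameter $s$. This is a bounded perturbation. At $s=0$ one sees the torsions of all the intersections, while the torsion tends to $1$ as $s\to\infty$. If each open set is listed twice, a local symmetry makes the variation in $s$ negligible.

The use of a coupling parameter recalls the transmission conditions of Vishik and Lesch. Localization by the wave equation is the method of Cheeger, Gromov and Taylor \cite{CGT}. To compute the constant we use a weighted form of the Brianchon--Gram identity of convex geometry. It reduces the problem to harmonic oscillators on cones, which were analyzed in \cite{AC} and used for torsion in \cite{Lud}. Related spectral invariants of a smooth link occur in \cite{MV,HS}.

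Sections 2 to 5 set up the two torsions, and sections 6 to 8 prove the theorems. The proofs of the analytic Lemmas \ref{tame}, \ref{heat} and \ref{expand} are collected in \S 9. They do not depend on the theorems.

\section{Coupling the $L^2$ de Rham complex to a flat bundle:}

Let $\mathcal K$ be a finite simplicial complex in which every simplex is a face of an $n$-simplex, $n\ge1$, and every $(n-1)$-simplex is a face of at most two. Its polyhedron $X$ is called a \emph{pseudomanifold}. The \emph{regular part} consists of the open $n$-simplices and those open $(n-1)$-simplices which lie in two $n$-simplices.

A piecewise flat metric $g_0$ makes the regular part a flat Riemannian manifold. A measurable metric $g$ on it is \emph{admissible} if $C^{-1}g_0\le g\le Cg_0$ for some $C$. Forms are always taken on the regular part.

Let $F$ be a flat complex bundle over $X$. Let $d$ be the exterior derivative on its maximal domain, the $F$-valued $L^2$ forms whose distributional derivative is in $L^2$. The metric $g$ gives a bilinear pairing between $F$-valued and $F^*$-valued $L^2$ forms. Let $\delta$ be the transpose of the operator $d$ for $F^*$, and set
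$$
D=d+\delta,\qquad \Delta=D^2=d\delta+\delta d .
$$
In a flat local frame these are the operators for the trivial bundle. For estimates, choose a Lipschitz Hermitian metric on $F$. It identifies the operator $d$ for $F^*$ with a bounded perturbation of $d$. Hence $D=D^0+A$, where $D^0=d+d^*$ is self-adjoint and $A$ is bounded.

A smoothly triangulated compact Riemannian manifold, possibly with boundary or corners, is an example. Removing the skeleton of codimension two does not alter the maximal domain, because this set can be cut off by bounded functions whose gradients tend to zero in $L^2$. For a manifold with boundary, $\Delta$ is the flat Laplacian of \cite{CM} with absolute boundary conditions.

\vspace{.1in}
Some local models are needed. Let $\mathcal V$ be the set of vertices, and embed $X$ in $\R^{\mathcal V}$ by the barycentric coordinates $x_v$. For $\rho,I\subset\mathcal V$ put
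\begin{align*}
T_\rho&=\Big\{x:\ \sum x_v=1,\ \ \rho\cup\supp x\in\mathcal K,\ \ x_w\ge0\text{ for }w\notin\rho\Big\},\\
U_{\rho,I}&=T_\rho\cap\{x_v>0\text{ for all }v\in I\}.
\end{align*}
The simplex $\rho\cup\supp x$ determines the stratum of $x$, and so also the regular part. The set $U_{\rho,I}$ is empty unless $\rho\cup I$ is a simplex or is empty. One has $T_\emptyset=X$, and $U_{\emptyset,\sigma}$ is the open star $\st\sigma$. Note that
\begin{equation}\label{gram}
U_{\rho,I}=U_{\rho\cup\{v\},I}\qquad\text{for }v\in I .
\end{equation}

Suppose that $g$ is piecewise flat and that the simplex $\sigma$ has codimension $k$. Then $T_\sigma$ is the tangent cone $\R^{n-k}\times C(L_\sigma)$. For $k\ge2$ the link $L_\sigma$ is a pseudomanifold of dimension $k-1$ with a piecewise spherical, hence admissible, metric, and $C(L_\sigma)$ is the infinite metric cone on it. For $k\le1$ the factor $C(L_\sigma)$ is a point, a line or a half-line.

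Write $|vw|$ for the length of an edge, and define
$$
f(x)=-\tfrac12\sum_{\text{edges }vw}x_vx_w\,|vw|^2 .
$$
Let $r$ be the distance in $T_\sigma$ from the barycenter $o$ of $\sigma$. The identity $r^2=\sum x_v|v-o|^2+2f(x)$ shows that on $T_\sigma$
\begin{equation}\label{quad}
f=r^2/2+\ell+\text{constant},
\end{equation}
where $\ell$ is continuous, piecewise linear, and homogeneous of degree one about $o$. For real $a$, let $T_\sigma(a)$ denote $T_\sigma$ with $F=\C$ and with the volume multiplied by $e^{-r^2/2-a\ell}$. Weighted volumes are used both in the $L^2$ norm and in the pairing which defines $\delta$.

A \emph{piece} is a set $U_{\rho,I}$ in one of the following settings:

(i) $\rho=\emptyset$, the metric is admissible, and $F$ is arbitrary;

(ii) the metric is piecewise flat, $F=\C$, and the volume is multiplied by $e^{-uf}$ for a fixed $u>0$.

Let $\|\cdot\|_m$ denote the norm of the Schatten class $\mathcal S_m$.

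\begin{lemma}\label{tame}
On every piece and on every $T_\sigma(a)$, the resolvent of $D$ lies in $\mathcal S_m$ for some integer $m$. If $\sigma=\rho\cup I$ is a simplex, restriction from $U_{\rho,I}$ or $T_\sigma(a)$ to $\st\sigma$, or to a copy of $\st\sigma$ shrunk toward the barycenter, is an isomorphism on the cohomology of $d$.
\end{lemma}

Thus $D$ has discrete spectrum, lying within distance $\|A\|$ of that of $D^0$. The operator $\Delta$ preserves degrees, and its resolvent commutes with $d$ and $\delta$.

\begin{lemma}[Heat estimates]\label{heat}
Let $D=D^0+A$, with $D^0$ self-adjoint and $\|A\|\le\omega$. Put $\kappa=2\omega+1$ and $R=(D-i\kappa)^{-1}$.

(a) One has $\|R\|_m\le2\|(D^0-i)^{-1}\|_m$ and
$$
\|e^{-tD^2}\|_1\le C_m\|R\|_m^m\,(\kappa+t^{-1/2})^m e^{2t\omega^2}.
$$

(b) Let $D',R'$ be a second such pair. Suppose that $D$ acts on a space of forms, and that $h$ is a bounded real function preserving $\dom D$, with $[D,h]$ bounded. Let $J$ be a bounded operator taking $\dom D'$ to $\dom D$, such that $DJ-JD'$ is bounded with range supported in $\{h\le0\}$. If $\varphi$ is a bounded function supported in $\{h\ge1\}$, then as $t\to0$
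$$
\|\varphi(e^{-tD^2}J-Je^{-tD'^2})\|_1\le O(t^\infty)\big(\|\varphi R^m\|_1\|J\|+\|\varphi JR'^m\|_1\big).
$$
The implied constants depend only on $m$, $\omega$ and $\|[D,h]\|$.
\end{lemma}

In particular, suppose that two spaces with flat bundles are identified over $\{x_v>0\}$. Take for $J$ this identification times a cutoff function of $x_v$. Then (b) shows that the local heat traces agree to order $O(t^\infty)$ where $x_v$ is bounded away from zero, provided the trace norms on the right are finite.

\section{Quotients of algebraic torsions:}

A \emph{bi-complex} is a finite dimensional graded space $V$ with differentials $d$ and $\delta$ of degrees $+1$ and $-1$. No relation between them is assumed. Its torsion \cite[\S5]{CM} is the composite of the two standard isomorphisms
$$
\tau(V):\ \det H_*(V,\delta)\longrightarrow\det V\longrightarrow\det H^*(V,d),
$$
multiplied by a sign which depends only on the dimensions of the $V^q$ and the ranks of the differentials.

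Put $w_q=(-1)^{q+1}q$. Claims B and C of \cite[\S5]{CM} state that if $\Delta=d\delta+\delta d$ is invertible on $V'$, then $V'$ is acyclic for both differentials and
\begin{equation}\label{stab}
\tau(V')=\prod_q(\det\Delta_q)^{w_q},\qquad \tau(V\oplus V')=\tau(V)\tau(V').
\end{equation}
Call a bi-complex \emph{elementary} if it is a sum of two-term complexes $\C\rightleftarrows\C$ with both maps the identity. Adding an elementary bi-complex does not change the torsion.

Suppose isomorphisms $H^*(W,d)\cong H^*(V,d)$ and $H_*(W,\delta)\cong H_*(V,\delta)$ are given. Then $[V:W]=\tau(V)/\tau(W)$ is a nonzero number. Working with these numbers will take care of all signs. Write $\sdet$ for the alternating product of the determinants in the various degrees.

\begin{lemma}\label{alg}
(A) If the given isomorphisms are induced by isomorphisms of complexes $\Phi:(W,d)\to(V,d)$ and $\Psi:(W,\delta)\to(V,\delta)$, then $[V:W]=\sdet(\Phi^{-1}\Psi)$. Such $\Phi,\Psi$ always exist after adding elementary bi-complexes to $V$ and $W$.

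(B) The quotient is multiplicative for direct sums, and is inverted by a shift of degree by one. It is unchanged if all differentials change sign.

(C) Suppose the differentials depend continuously on a parameter $s$. Suppose each of the two given isomorphisms is induced by a continuous family of chain maps, in either direction. Then $[V_s:W_s]$ is continuous, even where the Betti numbers jump.
\end{lemma}

\begin{proof}
(A) The signs for $V$ and $W$ agree, so the formula follows from the naturality of the standard isomorphisms. Elementary summands can be added to make the ranks of $d$ agree in each degree. As the Betti numbers agree, so then do the dimensions and the ranks of $\delta$. Splitting the complexes gives $\Phi$ and $\Psi$. Part (B) follows from (A).

(C) Work near a fixed $s$, first with the differential $d$. Add an elementary complex to the source of the chain map, and extend the map continuously so that it is onto. Its kernel is a continuous family of acyclic complexes, so it is locally isomorphic to a fixed elementary complex. A chain map to a two-term complex $\C\to\C$ is specified by one arbitrary linear functional. Hence there is a continuous family of chain retractions onto the kernel.

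This gives a continuous family $\Phi_s$ as in (A), and $\Psi_s$ is obtained in the same way. The difference between the elementary complexes added to $V$ and to $W$ is determined by dimensions. After enlarging them, the same ones therefore serve for $\Phi_s$ and $\Psi_s$. Now apply (A).
\end{proof}

\section{Definition of the analytic torsion:}

Consider one of the spaces of Lemma \ref{tame}. Choose $K>0$ which is not the real part of an eigenvalue of $\Delta$. Let $V$ be the sum of the generalized eigenspaces with $\Re\lambda<K$. It is a bi-complex. Since $\Delta$ is invertible on the complementary spectral subspace, $V$ computes the cohomology of $d$ and the homology of $\delta$. The space $V$ for $F^*$ is dual to that for $F$, with $d$ and $\delta$ interchanged by transposition.

With $\gamma$ the Euler constant, put
$$
\Lambda(z)=\exp\Big(-\int_1^\infty e^{-tz}\frac{dt}t\Big)=e^\gamma z\exp\Big(-\int_0^1(1-e^{-tz})\frac{dt}t\Big).
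$$
The second expression shows that $\Lambda(z)/z$ is entire and nowhere zero. For $\e>0$ define
\begin{equation}\label{cutoff}
\tau_\e=\tau(V)\prod_q\Big[\prod_{\Re\lambda<K}\frac{\Lambda(\e\lambda)}{\lambda}\prod_{\Re\lambda>K}\Lambda(\e\lambda)\Big]^{w_q},
\end{equation}
where $\lambda$ runs over the eigenvalues of $\Delta_q$ with algebraic multiplicity. By (\ref{stab}) this is independent of $K$.

Let $\Theta(t)=\sum w_q\Tr e^{-t\Delta_q}$, and let $\Theta^>$ be the part coming from $\Re\lambda>K$. By Lidskii's theorem, these eigenvalues contribute $\exp(-\int_\e^\infty\Theta^>(t)\,dt/t)$ to (\ref{cutoff}), and
\begin{equation}\label{deps}
\e\,\partial_\e\log\tau_\e=\Theta(\e).
\end{equation}

Suppose that there is a finite expansion
\begin{equation}\label{asym}
\Theta(t)=\sum_{j\ge0}a_jt^{-j/2}+O(t^{1/2}).
\end{equation}
Then $\zeta(z)=\Gamma(z)^{-1}\int_0^\infty t^{z-1}\Theta^>(t)\,dt$ is regular at zero. The analytic torsion of Cappell and Miller is $\tau_{an}=\tau(V)e^{-\zeta'(0)}$. Splitting the integral at $t=\e$ gives
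\begin{equation}\label{finite}
\tau_\e=\tau_{an}\exp\Big(a_0(\gamma+\log\e)-\sum_{j>0}\frac{2a_j}j\e^{-j/2}+o(1)\Big).
\end{equation}
Thus $\tau_{an}$ is the finite part of $\tau_\e$. The same formulas define the quotient of two analytic torsions whenever the difference of their functions $\Theta$ satisfies (\ref{asym}).

\section{Combinatorial torsion for flat bundles over pseudomanifolds:}

An $i$-simplex of the barycentric subdivision is a flag $\eta_0<\dots<\eta_i$ of simplices of $\mathcal K$. It is \emph{allowable} if, for each $k\ge2$, its intersection with the $(n-k)$-skeleton is empty or has dimension at most $i-k+\lfloor(k-2)/2\rfloor$. Let $IC_i$ be the group of integral chains which, together with their boundaries, consist of allowable flags. Its homology is the intersection homology $IH_*$ for the lower middle perversity.

The intersection of a flag with a skeleton is an initial segment of the flag. So deleting $\eta_0$ from an allowable flag leaves an allowable flag. Every non-allowable term in its boundary therefore still begins with $\eta_0$. It follows that
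$$
IC_i=\bigoplus_\eta IC_i^\eta,
$$
where $IC_i^\eta$ consists of the intersection chains whose flags begin with $\eta$.

Let $F_\eta$ be the space of flat sections over the closed star of $\eta$. For $\sigma\subset\mathcal V$ put
$$
W_\sigma(F)=\bigoplus_{\eta\supset\sigma}\Hom(IC^\eta_*,F_\eta).
$$
This is the intersection cochain complex of the dual block of $\sigma$, or of $X$ when $\sigma=\emptyset$. Choose a $\Z$-basis of each $IC_i^\eta$. The bases put $W_\sigma(F)$ in duality with $W_\sigma(F^*)$. Let $\delta$ be the transpose of the coboundary of the latter. Then $\delta$ is the boundary operator on intersection chains with coefficients in $F$. Define
$$
\tau_{comb}(X,F)=\tau(W_\emptyset(F))\in\det IH^*(X,F)\otimes\big(\det IH_*(X,F)\big)^{-1}.
$$
A change of basis has determinant $\pm1$ and enters twice, so it has no effect by Lemma \ref{alg}(A). This is a complex valued counterpart of the square of Dar's torsion.

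For $F=\C$, the Smith normal form shows that
\begin{equation}\label{smith}
\tau(W_\sigma(\C))=\prod_q|\Tor IH_q|^{2(-1)^q}
\end{equation}
with respect to dual integral bases of homology and cohomology. Here $\Tor IH_q$ is the torsion subgroup of the integral intersection homology of the block.

The next lemma is the de Rham theorem of Cheeger \cite{C2}, in the sheaf form of \cite{CGM}. We recall the argument in order to record its naturality.

\begin{lemma}\label{derham}
Fix $\rho$ and one of the settings (i), (ii). Consider the diagrams of cochain complexes and restriction maps
$$
I\mapsto(\dom d\text{ on }U_{\rho,I}),\qquad I\mapsto W_{\rho\cup I}(F).
$$
They are joined by a chain of quasi-isomorphisms of diagrams. The induced isomorphisms on cohomology are canonical.
\end{lemma}

\begin{proof}
On $T_\rho$, let $\mathcal L$ be the sheaf of forms which, with their derivatives, are in $L^2$ near each point, singular points included. It is fine. Let $\mathcal I(U)$ be the dual of the complex of PL intersection chains of $U$ with coefficients in $F^*$. This is a complex of flabby sheaves. Both complexes resolve $F$ off the strata of codimension at least two, where the space is a manifold with boundary.

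Along a stratum of codimension $k\ge2$, both have the following property. The stalk cohomology vanishes for $q\ge k/2$, and for $q<k/2$ it maps isomorphically to the cohomology of a small neighborhood with the stratum removed. For $\mathcal I$ this is the cone formula \cite{F}. For $\mathcal L$ it is Cheeger's calculation (\ref{poincare}) below. By \cite[\S3.5]{GM}, these properties determine a complex of sheaves, extending $F$, up to a unique isomorphism in the derived category. So $\mathcal L(U)$ and $\mathcal I(U)$ are quasi-isomorphic, naturally in $U$.

Let $U=U_{\rho,I}$ and $\sigma=\rho\cup I$. It remains to treat the maps $\dom d\to\mathcal L(U)$ and $\mathcal I(U)\to W_\sigma(F)$. Simplicial intersection chains on a barycentric subdivision compute PL intersection homology \cite[Chapter 3]{F}. This settles the case $\sigma=\emptyset$.

Otherwise, the inclusions in $U$ of the dual block of $\sigma$, and of any shrunken copy of $\st\sigma$, are stratum preserving homotopy equivalences. They induce isomorphisms on intersection homology \cite[Chapter 4]{F}. This settles the second map. It also shows that $\mathcal L(U)$ is quasi-isomorphic to its stalk at the barycenter of $\sigma$. So is $\dom d$, by Lemma \ref{tame}.
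\end{proof}

Applying the lemma to $F^*$ and transposing identifies the homologies of $\delta$ as well. So each piece has a well defined number
$$
c_\e(U_{\rho,I},F)=\tau_\e(U_{\rho,I},F)\big/\tau(W_{\rho\cup I}(F))\ \in\C^* .
$$
It is $1$ for an empty piece. The number $c_\e(T_\sigma(a))$ is defined in the same way. When $F=\C$, the bundle is omitted from the notation. In that case $c_\e>0$. Indeed $\Delta$ is real and self-adjoint, $V$ can be taken to be the space of harmonic forms, and (\ref{smith}) is positive.

\section{A Mayer--Vietoris formula:}

\begin{thm}[Mayer--Vietoris formula]\label{MV}
Fix $\rho$ and one of the settings (i), (ii). Then, as $\e\to0$,
$$
\prod_{I\subset\mathcal V}c_\e(U_{\rho,I},F)^{(-1)^{|I|}}=1+O(\e^\infty).
$$
\end{thm}

\begin{proof}
List every vertex twice. That is, let $\mathcal J=\mathcal V\times\{1,2\}$, and for $I\subset\mathcal J$ let $\bar I$ be its image in $\mathcal V$. The sum of $(-1)^{|I|}$ over all $I$ with a given image is $(-1)^{|\bar I|}$. So the product may be taken over $I\subset\mathcal J$.

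Introduce anticommuting symbols $e_i$, $i\in\mathcal J$, and set
$$
\mathcal H=\bigoplus_{I\subset\mathcal J}e_I\otimes L^2\Omega^*(U_{\rho,\bar I},F),\qquad
\mathcal W=\bigoplus_{I\subset\mathcal J}e_I\otimes W_{\rho\cup\bar I}(F).
$$
Let $p_j$ be the projection on the summands with $j\in I$, and let $p=\sum p_j$. The total degree is $N=p+q$, and $\Str$ is the supertrace for this grading. Let $d$ and $\delta$ act with the sign $(-1)^p$.

Let $b_i$ be multiplication by $e_i$ combined with restriction. Its transpose $b_i^*$ is contraction combined with extension by zero. On $\mathcal H$ it is also the Hilbert adjoint of $b_i$. Put $b=\sum b_i$ and
$$
d_s=d+sb,\qquad\delta_s=\delta+sb^*,\qquad D_s=d_s+\delta_s,\qquad\Delta_s=D_s^2 .
$$
Restriction preserves maximal domains, so $d_s^2=0$. By transposition $\delta_s^2=0$.

The domain of $D_s$ is independent of $s$. For real $s$ one has $D_s=D_s^0+A$, with $D_s^0$ self-adjoint and $A$ independent of $s$. The resolvent identity gives $\|R_s\|_m\le C(1+|s|)$. Let $\tau_\e(s)$ be the torsion (\ref{cutoff}) of $(\mathcal H,d_s,\delta_s)$. Heat operators and spectral projections are contour integrals of the resolvent. So, locally in $s$, the spaces $V_s$ and the scalar factor in (\ref{cutoff}) depend analytically on $s$.

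\vspace{.1in}
\textbf{Step 1: For $s\ne0$, $\mathcal W$ is acyclic for both differentials and has torsion $1$.}

With the differentials $sb,sb^*$ alone, $\mathcal W$ is a direct sum over the simplices $\eta\supset\rho$. The summand for $\eta$ is $\Hom(IC^\eta_*,F_\eta)$ tensored with an exterior algebra on $2|\eta|\ge2$ generators. Its Laplacian is the scalar $2|\eta|s^2$. Since $\sum_p(-1)^p(p+q)\binom{2|\eta|}{p}=0$, its torsion is $1$ by (\ref{stab}).

Filtering by $q$ shows that $yd+sb$ and $y\delta+sb^*$ are acyclic for every $y$. For $y\ne0$ they are conjugate to $d_s$ and $\delta_s$ by $y^q$ and $y^{-q}$ respectively. As $\sdet y^{2q}=1$, Lemma \ref{alg}(A) shows that the torsion is independent of $y\neq 0$. Now let $y\to0$.

\vspace{.1in}
\textbf{Step 2: As $s\to0$, $\tau_\e(s)$ tends to the product in the theorem.}

Lemma \ref{derham} joins $(\mathcal W,d+b)$ to $(\dom d,d+b)$ by maps which preserve the filtration by $p$ and are quasi-isomorphisms on the graded pieces. Over a field, such maps have filtered homotopy inverses. So there is a chain map $\sum_{j\ge0}\Phi_j:\mathcal W\to\dom d$, where $\Phi_j$ raises $p$ by $j$ and $\Phi_0$ induces the de Rham isomorphisms.

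Then $\sum s^j\Phi_j$ is a quasi-isomorphism for $d_s$, for every $s$. Composing with the spectral projection gives continuous quasi-isomorphisms $(\mathcal W,d_s)\to(V_s,d_s)$. Doing the same for $F^*$ and transposing gives $(V_s,\delta_s)\to(\mathcal W,\delta_s)$.

By Step 1, $\tau_\e(s)$ is therefore a nonzero number for $s>0$. It is analytic in $s$ and equals $\tau_\e(s)/\tau(\mathcal W,d_s,\delta_s)$. This quotient is continuous at $s=0$ by Lemma \ref{alg}(C). Its value there is the required product, by Lemma \ref{alg}(B).

\vspace{.1in}
\textbf{Step 3: As $s\to\infty$, $\tau_\e(s)$ tends to $1$.}

At each point some $x_v$ is at least $1/(n+1)$. Put $\theta=1/(2n+2)$. Choose a Lipschitz partition of unity $\varphi_v$, with $\varphi_v$ supported in $\{x_v\ge\theta\}$. Choose smooth functions $\psi_v$ of $x_v$, with values in $[0,1]$, equal to $1$ for $x_v\ge\theta/2$ and to $0$ for $x_v\le\theta/4$.

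If $i$ lies over $v$, then $\psi_vb_i$ and $\psi_vb_i^*$ both preserve $\dom d$, and hence also $\dom\delta$. Over $\{x_v>0\}$, the operators $b_i,b_i^*$ anticommute with $d$, $\delta$ and all $b_j,b_j^*$ with $j\ne i$. There they also satisfy $b_ib_i^*+b_i^*b_i=1$.

Let $\xi\in\dom D_s$, $\xi_v=\varphi_v\xi$ and $Q=\psi_v(b_i+b_i^*)$. Then $(D_s^0Q+QD_s^0)\xi_v=2s\xi_v$. Pairing with $\xi_v$ gives
$$
s\|\xi_v\|\le\|D_s^0\xi_v\|\le\|D_s^0\xi\|+C\|\xi\| .
$$
Sum over $v$. For some $c>0$ and all large $s$, it follows that $D_s^0$ has no spectrum in $(-cs,cs)$.

Now integrate $(z-i\kappa)^me^{-tz^2}(z-D_s)^{-1}$ around the half-strips $|\Re z|\ge cs/2$, $|\Im z|\le\|A\|+1$, and multiply by $R_s^m$. For large $s$ and $ts^2\ge1$ this gives
\begin{equation}\label{large}
\|e^{-t\Delta_s}\|_1\le Cs^{2m+1}e^{-c'ts^2}.
\end{equation}
For large $s$ one may take $V_s=0$. Hence $\log\tau_\e(s)=\int_\e^\infty\Str(Ne^{-t\Delta_s})\,dt/t$, which tends to zero.

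\vspace{.1in}
\textbf{Step 4: The variation in $s$.}

This is the computation of Ray and Singer. Put $\hat D=d_s-\delta_s=[N,D_s]$. Then $\hat D^2=-\Delta_s$ and $s\,\partial_sD_s=[p,\hat D]$. Since $\partial_sD_s$ is bounded, Duhamel's formula applies, and cyclicity of the supertrace gives
$$
s\,\partial_s\Str(Ne^{-t\Delta_s})=t\Str([p,\hat D]\hat De^{-t\Delta_s})=2t\,\partial_t\Str(p\,e^{-t\Delta_s}).
$$
Therefore
$$
s\,\partial_s\log\tau_\e(s)=-2S_\e(s),\qquad S_\e(s)=\Str(p\,e^{-\e\Delta_s}).
$$
This holds first for large $s$, and then for all $s>0$ by analyticity. Since $\tau_\e(s)$ has a nonzero limit at $s=0$, one must have $S_\e(0)=0$. By Steps 2 and 3, the product in the theorem equals
\begin{equation}\label{integral}
\exp\Big(2\int_0^\infty S_\e(s)\,\frac{ds}s\Big).
\end{equation}

\textbf{Step 5: The integral is $O(\e^\infty)$.}

Write $E=e^{-\e\Delta_s}$, so that $S_\e(s)=\sum_{v,j}\Str(\varphi_vp_jE)$. Given $v$ and $j$, choose an index $i\ne j$ over $v$. This is possible because each vertex was listed twice.

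The operator $J=\psi_v(b_i-b_i^*)$ is odd, commutes with $p_j$ and $\varphi_v$, and satisfies $J^2\varphi_v=-\varphi_v$. Moving one factor $J$ around the supertrace gives
$$
2\Str(\varphi_vp_jE)=\Str\big(Jp_j\,\varphi_v(EJ-JE)\big).
$$
The operator $D_sJ+JD_s$ is bounded, and is supported where $d\psi_v\ne0$. So Lemma \ref{heat}(b), with $D'=-D_s$, yields
$$
|S_\e(s)|\le(1+|s|)^m\,O(\e^\infty),
$$
uniformly for real $s$ and for complex $s$ with $|s|\le1$.

This bounds the part $1\le s\le1/\e$ of the integral in (\ref{integral}). On $0\le s\le1$, the Schwarz lemma improves the bound to $s\,O(\e^\infty)$. On $s\ge1/\e$, use (\ref{large}).
\end{proof}

\section{Comparison of the torsions: The Cheeger--M\"uller theorem for pseudomanifolds:}

\begin{thm}[Cheeger--M\"uller theorem for pseudomanifolds]\label{main}
Let $X$ be a compact pseudomanifold with an admissible metric, and let $F$ be any flat complex bundle over $X$. Then
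$$
\tau_\e(X,F)=c_\e(X)^{\rk F}\,\tau_{comb}(X,F)\,\big(1+O(\e^\infty)\big).
$$
The positive number $c_\e(X)$ is independent of $F$. It is local, in that
$$
c_\e(X)=\prod_\sigma c_\e(\st\sigma)^{(-1)^{\dim\sigma}}\,\big(1+O(\e^\infty)\big).
$$

(a) If $F_1,F_2$ have the same rank, the zeta regularized quotient of their analytic torsions exists, and
$$
\tau_{an}(X,F_1)\otimes\tau_{an}(X,F_2)^{-1}=\tau_{comb}(X,F_1)\otimes\tau_{comb}(X,F_2)^{-1}.
$$

(b) If (\ref{asym}) holds for the trivial line bundle, it holds for every $F$, and
$$
\tau_{an}(X,F)=c(X)^{\rk F}\,\tau_{comb}(X,F),\qquad c(X)=\frac{\tau_{an}(X,\C)}{\tau_{comb}(X,\C)}>0 .
$$
\end{thm}

\begin{proof}
Theorem \ref{MV} with $\rho=\emptyset$ expresses $c_\e(X,F)$ as the alternating product of the numbers $c_\e(\st\sigma,F)$, up to a factor $1+O(\e^\infty)$. Over a star, $F$ is trivial. So $c_\e(\st\sigma,F)=c_\e(\st\sigma)^{\rk F}$ by Lemma \ref{alg}(B). This proves the first two formulas.

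Lemma \ref{heat}(b), applied over the star of each vertex, gives $\Theta_F(t)-(\rk F)\Theta_\C(t)=O(t^\infty)$. Now (a) and (b) follow from (\ref{finite}).
\end{proof}

When $X$ is a PL manifold with boundary, its links are spheres or balls. Intersection homology is then ordinary homology, and \S\S5--7 apply equally with all simplicial chains in place of $IC_*$. The constant is unchanged, by (\ref{smith}). So the theorem shows that the two combinatorial torsions agree.

With all chains, $\delta$ is the coboundary of the dual cell complex, and $\tau_{comb}$ is the torsion of \cite[\S8]{CM}. We keep the line $\det H_*(X,F)$ on both sides, and thereby avoid choosing signs in Poincar\'e duality.

\begin{corollary}[Manifolds with boundary]\label{smooth}
Let $M$ be a compact smooth Riemannian manifold, possibly with boundary, of any dimension and not necessarily orientable. For every flat complex bundle $F$, with absolute boundary conditions,
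$$
\tau_{an}(M,F)=c(M)^{\rk F}\,\tau_{comb}(M,F).
$$
Here $c(M)=1$ if $M$ is closed, and $c(M)=2^{\chi(\partial M)/2}$ if the metric is a product near the boundary. In general $c(M)$ is the squared quotient of the Reidemeister norm by the Ray--Singer norm for the trivial line bundle, which \cite{BM} expresses by a local integral over $\partial M$.
\end{corollary}

\begin{proof}
The expansion (\ref{asym}) is classical in this case, so Theorem \ref{main}(b) applies. The values of $c(M)$ are the theorems of \cite{C1,M,BZ}, of \cite{Luck,V} and of \cite{BM} for the trivial line bundle.
\end{proof}

This corollary is the only place where an earlier Cheeger--M\"uller theorem is used.

\section{The constant for a piecewise flat metric:}

Let $X$ be piecewise flat. Let $L=L_\sigma$ be the link of a simplex of codimension $k\ge2$. Put $\alpha_q=k/2-q-1$ and
$$
Z_L(z)=\sum_q(-1)^q\sum_\lambda\Big(\sqrt{\alpha_q^2+\lambda}-\alpha_q\Big)^{-z},
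$$
where $\lambda$ runs over the nonzero eigenvalues of $\delta d$ on the $q$-forms of $L$.

\begin{lemma}\label{expand}
The expansion (\ref{asym}) holds on $X$ and on each $T_\sigma(0)$. The function $Z_L$ extends meromorphically, and is regular at zero.
\end{lemma}

Let $\beta_q$ be the rank of $IH_q(L,\Z)$. Let $v_q$ be the covolume of the lattice $\Hom(IH_q(L,\Z),\Z)$ in the real harmonic $q$-forms of $L$. Define
\begin{align*}
\mathfrak c(L)=e^{-Z_L'(0)}
&\prod_{q<k/2}\left[\Big(\frac{\sqrt\pi}{2^{\alpha_q}\Gamma(\alpha_q+1)}\Big)^{\beta_q}\frac1{v_q^2\,|\Tor IH_q(L,\Z)|^2}\right]^{(-1)^q}\\
\times&\prod_{q\ge k/2}\Big(\frac{2^{\alpha_q+1}\sqrt\pi}{\Gamma(-\alpha_q)}\Big)^{(-1)^q\beta_q}.
\end{align*}
For an $(n-1)$-simplex lying in only one $n$-simplex, put $\mathfrak c(L_\sigma)=\sqrt2$. For the other simplices of codimension at most one, put $\mathfrak c(L_\sigma)=1$.

\begin{thm}[Link formula]\label{flat}
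For every compact piecewise flat pseudomanifold $X$ and every flat complex bundle $F$ over $X$,
$$
\tau_{an}(X,F)=\Big[\prod_\sigma\mathfrak c(L_\sigma)^{(-1)^{\dim\sigma}}\Big]^{\rk F}\tau_{comb}(X,F).
$$
\end{thm}

\begin{proof}
By Theorem \ref{main}(b) and Lemma \ref{expand}, it suffices to take $F=\C$.

\vspace{.1in}
\textbf{Step 1: $\mathfrak c(L_\sigma)$ is the finite part of $c_\e(T_\sigma(0))$.}

The spectrum of $C(L)$ with the weight $e^{-r^2/2}$ is computed in \S9.2. Its contributions to $\Theta$ are as follows. An eigenvalue $\lambda$ as above contributes, after cancellation, the single eigenvalue $\sqrt{\alpha_q^2+\lambda}-\alpha_q$ with the sign $(-1)^q$. This gives $e^{-Z_L'(0)}$.

A harmonic $q$-form on $L$ contributes a sequence of eigenvalues with the sign $(-1)^q$. If $q<k/2$, the sequence is $2,4,6,\dots$. In this case the form also pulls back to a harmonic form, and its squared norm is multiplied by
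$$
\int_0^\infty r^{2\alpha_q+1}e^{-r^2/2}dr=2^{\alpha_q}\Gamma(\alpha_q+1).
$$
If $q\ge k/2$, the sequence is $2(j-\alpha_q)$, $j\ge0$. By Lerch's formula, the regularized product of the numbers $2(j+y)$, $j\ge0$, is $2^{1-y}\sqrt\pi/\Gamma(y)$. The integral intersection homology of the cone is that of $L$ in degrees $q<k/2$, and zero otherwise. Together with (\ref{smith}), these facts give $\mathfrak c(L)$.

On a line with Gaussian weight, the nonzero eigenvalues are $1,2,3,\dots$. Their regularized product $\sqrt{2\pi}$ equals $\|1\|^2$. On a product one has $\Theta=\chi_1\Theta_2+\chi_2\Theta_1$, where $\chi_i$ are the Euler characteristics of the two complexes. So the factor $\R^{n-k}$ has no effect. A half-line gives $\sqrt\pi/\sqrt{\pi/2}=\sqrt2$.

\vspace{.1in}
\textbf{Step 2: Inclusion and exclusion.}

Fix $0<u\le1/4$, and write $c_\e^u$ for $c_\e$ in setting (ii). Take the logarithm of Theorem \ref{MV}, multiply by $(-1)^{|\rho|}$, and sum over $\rho\subset\mathcal V$. By (\ref{gram}), the terms with $I\ne\emptyset$ cancel in pairs. There remains
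\begin{equation}\label{BG}
\log c_\e^u(X)=\sum_\sigma(-1)^{\dim\sigma}\log c_\e^u(T_\sigma)+o(1).
\end{equation}
Multiply lengths on $T_\sigma$ by $\sqrt u$. By (\ref{quad}), the weight becomes that of $T_\sigma(\sqrt u)$, up to a constant factor. Eigenvalues are divided by $u$, and the norms in each degree are rescaled. Hence
\begin{equation}\label{scale}
\log c_\e^u(T_\sigma)=\log c_{u\e}(T_\sigma(\sqrt u))+B_\sigma\log u+B_\sigma'u,
\end{equation}
with constants $B_\sigma,B_\sigma'$ independent of $u$ and $\e$.

\vspace{.1in}
\textbf{Step 3: Dependence on the weights.}

Conjugation by $e^{-a\ell/2}$ turns the operator $D$ of $T_\sigma(a)$ into $D_0+aA$ on the Hilbert space of $T_\sigma(0)$, with $A$ bounded. So the corresponding function $\Theta_a(t)$ is entire in $a$. By Lemma \ref{heat}(a), it is $O(t^{-m/2})$ for $|a|\le t^{-1/2}$ and $t\le1$. Cauchy's estimates give, for $|a|\le1/2$,
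$$
\Theta_a(t)=\sum_{j=0}^ma^j\Theta^{(j)}(t)+O(|a|^{m+1}t^{1/2}).
$$

The number $c_1(T_\sigma(a))$ is continuous in real $a$. Indeed the Betti numbers are constant, so the harmonic projections are continuous. The cohomology classes are represented by fixed forms pulled back from the link, whose products with $e^{-a\ell/2}$ vary continuously in $L^2$.

Integrating (\ref{deps}) from $\e$ to $1$ now gives
$$
\log c_\e(T_\sigma(a))=\log c_\e(T_\sigma(0))+\sum_{j=1}^ma^jM_{\sigma,j}(\e)+E_\sigma(a)+o(1).
$$
Here the functions $M_{\sigma,j}$ do not depend on $a$, and $E_\sigma(a)\to0$ as $a\to0$. The same argument applies to $X$, with $uf$ in place of $a\ell$.

Substitute these formulas and (\ref{scale}) in (\ref{BG}). For each fixed $u$, as $\e\to0$, the result has the form
\begin{equation}\label{functional}
\sum_{j=0}^mu^jP_j(\e)=\sum_{j=0}^mu^{j/2}M_j(u\e)+B\log u+E(u)+o(1),
\end{equation}
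where $E(u)\to0$ as $u\to0$, and
$$
P_0(\e)=\log c_\e(X),\qquad M_0(\e)=\sum_\sigma(-1)^{\dim\sigma}\log c_\e(T_\sigma(0)).
$$

\textbf{Step 4: Finite parts.}

No expansions are needed for the terms with $j>0$, because the finite part can be extended algebraically. Let $\mathcal G$ be the space of germs of functions at $\e=0^+$, modulo those tending to zero. It is a module over the principal ideal domain $\C[S]$, where $(SM)(\e)=M(\e/4)$. Its submodule $\C[\log\e]$ is divisible, since $S-z$ maps it onto itself for every $z\in\C$. So this submodule is injective.

Consider the finite sums of negative powers of $\e$ and a polynomial in $\log\e$. The map which discards the negative powers is $\C[S]$-linear. By injectivity it extends to a $\C[S]$-linear map $\Pi:\mathcal G\to\C[\log\e]$.

Apply $\Pi$ to (\ref{functional}) with $u=4^{-i}$, and write $y=\log\e$. As $i\to\infty$, the terms with $j>0$ tend to zero, being positive powers of $u$ times polynomials in $\log u$. So for each $y$,
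$$
(\Pi P_0)(y)-(\Pi M_0)(y+\log u)-B\log u\longrightarrow0 .
$$
The left side is a polynomial in $\log u$, so it vanishes identically. In particular $\Pi P_0=\Pi M_0$.

Evaluate at $y=-\gamma$. By Lemma \ref{expand}, (\ref{finite}) and Step 1, this reads $\log c(X)=\sum(-1)^{\dim\sigma}\log\mathfrak c(L_\sigma)$.
\end{proof}

\textbf{Example:} A circle of any length has $\mathfrak c=1$. An arc of length $\theta$ has $e^{-Z'(0)}=\sqrt{2\theta}$ and $v_0^2=\theta$, so $\mathfrak c=\sqrt{2\pi/\theta}$. For a simply connected plane polygon with angles $\theta_v$, the theorem therefore gives
$$
\frac{\det'\Delta_{\rm Neumann}}{\text{Area}\cdot\det\Delta_{\rm Dirichlet}}=\prod_v\sqrt{\pi/\theta_v}\ .
$$
This is $4$ for a rectangle, $3\sqrt3$ for an equilateral triangle, and $4\sqrt2$ for an isosceles right triangle. These values agree with the explicit spectra of the three figures.

\section{Heat operators and zeta functions on cones:}

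\subsection{Proof of Lemma \ref{heat}:}

The bound on $\|R\|_m$ follows from a Neumann series. The group $e^{iyD}$ has norm at most $e^{\omega|y|}$, and
$$
e^{-tD^2}=\int G_t(y)e^{iyD}dy,\qquad G_t(y)=(4\pi t)^{-1/2}e^{-y^2/4t}.
$$
Integration by parts writes this as
\begin{equation}\label{parts}
R^m\int\big[(i\partial_y-i\kappa)^mG_t\big](y)\,e^{iyD}dy,
\end{equation}
which gives (a).

For (b), put $B=DJ-JD'$. For $z>0$ one has $e^{zh}De^{-zh}=D-z[D,h]$. Hence
$$
\|\varphi e^{iyD}B\|\le C\exp\big(-z+|y|(\omega+z\|[D,h]\|)\big).
$$
Letting $z\to\infty$ shows that $\varphi e^{iyD}B=0$ for $|y|<\|[D,h]\|^{-1}$. By Duhamel's formula, $\varphi(e^{iyD}J-Je^{iyD'})=0$ on the same interval.

In the difference to be estimated, $G_t$ may thus be replaced by $(1-\chi)G_t$, where $\chi$ is supported in this interval and equals $1$ near zero. After this replacement the integral in (\ref{parts}) has norm $O(t^\infty)$, both for $D$ and for $D'$. This proves (b). \qed

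\subsection{The spectrum of a cone with Gaussian weight:}

We separate variables as in \cite{C3,AC}. Let $L$ have dimension $k-1\ge1$, and suppose its resolvent is in a Schatten class. Give $C(L)$ the weight $e^{-r^2/2}$.

Over a compact interval of $r$, the maximal complex is the tensor product of the maximal complexes of the interval and of $L$; see \cite{BL}. So the maximal complex of the cone is the orthogonal sum of the maximal complexes of the following blocks. Write $\alpha=\alpha_q$.

\vspace{.1in}
\emph{Blocks of a coexact eigenform.} Let $\phi$ be a $q$-form with $\delta d\phi=\lambda\phi$, $\lambda>0$. Put $\nu=\sqrt{\alpha^2+\lambda}$. The block consists of the forms
$$
\xi_0\,\phi,\qquad\xi_1\,dr\wedge\phi+\xi_2\,d\phi,\qquad\xi_3\,dr\wedge d\phi,
$$
with $\xi_i$ functions of $r$. In degrees $q$ and $q+2$ the Laplacians are
$$
-\xi_0''-\Big(\frac{2\alpha+1}r-r\Big)\xi_0'+\frac\lambda{r^2}\xi_0,\qquad
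-\Big(\xi_3'+\Big(\frac{2\alpha-1}r-r\Big)\xi_3\Big)'+\frac\lambda{r^2}\xi_3 .
$$
Both are Friedrichs extensions. For the first, the maximal domain forces $\xi_0/r$ to be square integrable, so $\xi_0$ can be cut off at $r=0$. For the second, $\delta$ has its minimal domain.

The eigenfunctions are $r^{\nu-\alpha}$, respectively $r^{\nu-\alpha+1}$, times Laguerre polynomials in $r^2/2$. The eigenvalues are
$$
\nu-\alpha+2j,\qquad\text{respectively}\qquad\nu-\alpha+2+2j,\qquad j\ge0 .
$$
A closed form of the middle degree has $\xi_1=\xi_2'$. It is the limit of the forms $d(\chi\xi_2\phi)$, for cutoffs $\chi$ at infinity. So the block has no harmonic forms, and its middle spectrum is the union of the two lists. Its contribution to $\Theta(t)$ is $(-1)^qe^{-t(\nu-\alpha)}$.

\vspace{.1in}
\emph{Blocks of a harmonic form.} These consist of the forms $\xi_0\phi$ and $\xi_1dr\wedge\phi$. The operator on $\xi_0$ is the one above, with $\lambda=0$.

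If $q<k/2$, then $\alpha>-1$. The polynomials in $r^2$ lie in the domain and are complete, so the eigenvalues are $0,2,4,\dots$. If $q\ge k/2$, then $\alpha\le-1$ and the operator is essentially self-adjoint. Its eigenfunctions are $r^{-2\alpha}$ times polynomials in $r^2$, with eigenvalues $2(j-\alpha)$.

In both cases there is no harmonic form of degree $q+1$. The only candidate, $\xi_1=r^{-2\alpha-1}e^{r^2/2}$, is not square integrable at infinity.

\vspace{.1in}
It follows that $T_\sigma(0)$ has its resolvent in a Schatten class whenever $L_\sigma$ does. Its cohomology is represented by the pullbacks of the harmonic forms of $L_\sigma$ of degree less than $k/2$. For $k\le1$ the operators are the usual harmonic oscillators, and the cohomology consists of the constants.

\subsection{Proof of Lemma \ref{tame}:}

The first assertion is a polyhedral version of a theorem in \cite{AC}. It suffices to prove it for $D^0$. By the min-max principle for $d^*d$, the assertion is unaffected by bi-Lipschitz maps and by passing to equivalent $L^2$ norms.

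Argue by induction on $n$. The assertion then holds for the links, and so for $T_\sigma(0)$ by \S9.2. In polar coordinates on $T_\sigma$, consider the map
$$
(r,\vartheta)\mapsto(r+a\chi(r)\ell(\vartheta),\vartheta),
$$
where $\chi$ vanishes on a large interval $[0,r_0]$ and then increases slowly to $1$. This map is bi-Lipschitz, preserves the strata, and pulls $r^2/2$ back to $r^2/2+a\ell+O(1)$. It therefore identifies the complexes of $T_\sigma(a)$ and $T_\sigma(0)$, and is the identity on the star. By rescaling, the weights $e^{-uf}$ on $T_\sigma$ are covered too.

Next consider $X$, where one may take $g=g_0$. Multiplication by a cutoff supported in $\st v$ maps $\dom D$ boundedly into $\rk F$ copies of the domain on $T_v(0)$. By a partition of unity, the inclusion $\dom D\subset L^2$ is in a Schatten class.

Finally, let $\sigma=\rho\cup I$ be a simplex, and let $Y$ be its closed star. This is itself a pseudomanifold, with the same regular part as $\st\sigma$. The piece $U_{\rho,I}$ has the same regular part as the space $T_{\rho\setminus I}$ formed from $Y$. So the first assertion holds for all pieces.

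For the second assertion, use Cheeger's calculation \cite{C2}, which applies because $d$ has closed range on the links. Let $\mathbb B$ be a ball, and $C_1(L)$ a finite cone of dimension $k\ge2$. Then pullback gives
\begin{equation}\label{poincare}
H^q(\mathbb B\times C_1(L))=\begin{cases}H^q(L),&q<k/2,\\0,&q\ge k/2.\end{cases}
\end{equation}
If the cone is replaced by its part $0<r_1<r<r_2$, pullback is an isomorphism in all degrees. For $k\le1$ one uses the ordinary $L^2$ Poincar\'e lemma.

A radial bi-Lipschitz map carries an open star to such a product. So shrinking an open star does not change its cohomology. This suffices if $\rho\subset I$. Otherwise, compare (\ref{poincare}) with \S9.2 for the simplex $\rho\setminus I$ of $Y$. Restriction from its tangent cone to its open star in $Y$ is seen to be an isomorphism on cohomology. That open star has the same regular part as $\st\sigma$. \qed

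\subsection{Proof of Lemma \ref{expand}:}

The expansion on $X$ is essentially due to Cheeger \cite[\S7]{C3}. We give a proof which also covers boundaries and tangent cones. In this subsection the operators are unweighted, with $F=\C$.

Let $\varphi$ be a compactly supported Lipschitz function on $T_\sigma$. Comparison with $T_\sigma(0)$ shows that $\varphi R\in\mathcal S_m$. If $\psi$ is a similar function equal to $1$ on $\supp\varphi$, then $\varphi R=\varphi R\psi+\varphi R[D,\psi]R$. By induction, $\varphi R^j\in\mathcal S_{m/j}$ for $j\le m$. So Lemma \ref{heat}(b) applies on compact sets. Also, in each fixed degree $q$, there is a locally integrable function $k_t^\rho$ on $T_\rho$ with $\Tr(\varphi e^{-t\Delta_q})=\int\varphi k_t^\rho$.

Fix an $n$-simplex $\eta$. For $\rho\subset\eta$ let $\eta_\rho=\{x\in T_\rho:\supp x\subset\eta\}$. These sets increase with $\rho$. Define $h_t^\sigma$ on $\eta_\sigma$ by
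$$
h_t^\sigma=\sum_{\sigma\subset\sigma'\subset\eta}(-1)^{|\sigma'\setminus\sigma|}k_t^{\sigma'},
\qquad\text{so that}\qquad
k_t^\rho=\sum_{\rho\subset\sigma\subset\eta}h_t^\sigma\quad\text{on }\eta_\rho .
$$
For $w\in\eta\setminus\sigma$, pair the terms $\sigma'$ and $\sigma'\cup\{w\}$. By (\ref{gram}) and Lemma \ref{heat}(b), $h_t^\sigma$ is $O(t^\infty)$ in $L^1$ on compact subsets of $\{x_w>0\}$. In particular, $h_t^\emptyset$ is $O(t^\infty)$ in $L^1(\eta)$.

For $\sigma\ne\emptyset$, invariance under translations along $\sigma$ and under dilations gives
$$
h_t^\sigma(x)=t^{-n/2}H^\sigma(y/\sqrt t),\qquad y=(x_w)_{w\in\eta\setminus\sigma}.
$$
The estimate on $1\le|y|\le2$ then shows that all moments of $|H^\sigma|$ are finite.

Take $\varphi=1$ if $\rho=\emptyset$, and $\varphi=e^{-r^2}$ otherwise. The integral of $\varphi$ over the fiber of $\eta_\rho$ above $y$ is bounded, and is smooth in $y$ near zero. Taylor's formula gives a complete expansion of $\int_{\eta_\rho}\varphi h_t^\sigma$ in integer powers of $\sqrt t$.

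Summing over $\sigma$ and $\eta$ gives such an expansion for $\Tr e^{-t\Delta_q}$ on $X$, and for $\Tr(e^{-r^2}e^{-t\Delta_q})$ on each tangent cone. The Euclidean factor can be removed by induction on $q$. So the latter expansion also holds on $C(L)$.

\vspace{.1in}
Now use the blocks of \S9.2 without the weight. In a coexact block, the Laplacians in degrees $q$ and $q+2$ are Bessel operators of order $\nu$. By the Hankel transform, their heat densities with respect to $dr$ are
$$
\int_0^\infty e^{-ty^2}J_\nu(yr)^2\,ry\,dy .
$$
The middle degree is diagonalized by applying $y^{-1}d$ and $y^{-1}\delta$ to their generalized eigenfunctions. This replaces $J_\nu(z)^2$ by
$$
\sum_\pm\Big[\Big(J_\nu'\pm\frac\alpha zJ_\nu\Big)^2+\frac\lambda{z^2}J_\nu^2\Big]=J_{\nu-1}^2+J_{\nu+1}^2 .
$$
A harmonic block gives Bessel operators of orders $\alpha,\alpha+1$ if $\alpha>-1$, and of orders $-\alpha,-\alpha-1$ otherwise.

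For $\mu>-1$ and $t=\sinh^2(s/2)$, Weber's integral gives
$$
\int_0^\infty\!\!\int_0^\infty e^{-r^2-ty^2}J_\mu(yr)^2\,ry\,dy\,dr
=\frac12\int_0^\infty e^{-z\cosh s}I_\mu(z)\,dz=\frac{e^{-\mu s}}{2\sinh s}.
$$
Let $\Xi_q(s)=\sum e^{-\nu s}$, summed over the coexact eigenforms of degree $q$. Then on $C(L)$
$$
2\sinh s\,\Tr(e^{-r^2}e^{-t\Delta_q})=\Xi_q(s)+2\cosh s\ \Xi_{q-1}(s)+\Xi_{q-2}(s)+E_q(s),
$$
where $E_q$ is a finite sum of exponentials.

By induction on $q$, each $\Xi_q(s)$ has a complete expansion in integer powers of $s$. So does $\sum(-1)^qe^{\alpha_qs}\Xi_q(s)$, whose Mellin transform is $\Gamma(z)Z_L(z)$. Hence $Z_L$ is meromorphic and regular at zero.

By \S9.2, the function $\Theta(s)$ of $T_\sigma(0)$ differs from this last sum by a constant and finitely many geometric series. It therefore satisfies (\ref{asym}). \qed

\end{document}
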